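\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cc}{\textnormal{cc}}
\newcommand{\bcc}{\underline{\textnormal{cc}}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\newcommand{\VQP}{\mathsf{VQP}}
\newcommand{\metaVP}{\mathsf{metaVP}}
\newcommand{\metaVQP}{\mathsf{metaVQP}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calB}{\mathcal{B}}

\title{Algebraic natural proofs, learning, and border complexity}
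\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\VP$ has algebraic natural proofs if and only if general algebraic circuits can be learned from evaluation queries, in the worst case, at subexponential cost. This is an algebraic counterpart of the theorem of Carmosino, Impagliazzo, Kabanets and Kolokolova. It gives a worst-case hardness assumption that is necessary and sufficient for the algebraic natural proofs barrier.
We also prove that algebraic natural proofs convert polynomial-size approximations into exact circuits of subexponential size. Hence one family of polynomial border complexity and exponential circuit complexity would rule out all algebraic natural proofs for $\VP$.
Both results come from one theorem: the Taylor coefficients of any hard polynomial along low-dimensional affine subspaces form a hitting set for metapolynomials. The proof reads a metapolynomial as a partial differential equation and solves its Cauchy problem with a small circuit.
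\end{abstract}

{\small\textbf{2020 Math.~Subj.~Class.:} 68Q15, 68Q17, 68Q32, 12H05}

\section{Introduction}\label{sec:intro}

A lower bound proof often contains an algorithm. Razborov and Rudich \cite{RR97} observed that most Boolean circuit lower bounds supply an efficient test that tells easy truth tables from random ones. They showed that no such test works for general circuits if strong pseudorandom functions exist. Carmosino, Impagliazzo, Kabanets and Kolokolova \cite{CIKK16} later turned every such test into a learning algorithm. This paper establishes the link with learning for algebraic circuits, together with a link to border complexity.

In algebraic complexity the test is a \emph{metapolynomial}: a polynomial in the coefficients of the polynomial being tested. An algebraic natural proof for $\VP$, as introduced by Forbes, Shpilka and Volk \cite{FSV18} and by Grochow, Kumar, Saks and Saraf \cite{GKSS17}, is a sequence of efficiently computable nonzero metapolynomials that vanish on all polynomials with small circuits. Van den Berg, Dutta, Gesmundo, Ikenmeyer and Lysikov \cite{BDGIL24} showed that such proofs can be taken to be isotypic, and they single out their existence as the central question of algebraic metacomplexity.

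Unlike the Boolean barrier, the algebraic one has lacked an independent hardness assumption. In \cite{FSV18,GKSS17} it is derived from the existence of succinct hitting sets, which is a reformulation of the barrier. Kumar, Ramya, Saptharishi and Tengse \cite{KRST22} ruled out natural proofs for the larger class $\VNP$, assuming that the permanent is exponentially hard. For $\VP$, finding a compelling algebraic assumption is recorded as open in \cite{GGLST26}. In November 2026 two manuscripts announced that $\VP\neq\VNP$ \cite{Cla26,OAI26}; see \cite{Raz26} for an account. To our knowledge no natural proof has been extracted from them, and we do not use them.

We prove three statements.
\begin{itemize}
\item $\VP$ has algebraic natural proofs if and only if algebraic circuits can be learned in the worst case at subexponential cost (Theorem~\ref{thm:equiv}).
\item Algebraic natural proofs for $\VP$ give circuits of subexponential size for all of $\overline{\VP}$. An exponential gap between border and exact complexity therefore implies the barrier (Theorem~\ref{thm:border}).
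\item A single algebraic natural proof can be adapted to separate any given exponentially hard family from $\VP$ (Corollary~\ref{cor:complete}).
\end{itemize}
We do not decide whether $\VP$ has algebraic natural proofs. Nor do we derive the barrier from the hardness of the permanent or from Boolean cryptography.

\paragraph{Metapolynomials and circuits}
We follow the conventions of \cite{BDGIL24}, and the ground field is $\C$. Let $\C[y_1,\dots,y_k]_d$ be the space of forms of degree $d$. For $\mu\in\N^k$, the metavariable $c_\mu$ stands for the coefficient of $y^\mu$. A metapolynomial of \emph{format} $(\delta,d,k)$ is a homogeneous polynomial of degree $\delta$ in the $c_\mu$ with $|\mu|=d$. We always assume $d,k\geq1$.

Circuits have affine linear inputs, addition and multiplication gates of indegree two, and scalars on the edges. The size of a circuit is its number of vertices, and $\cc(f)$ is the least size of a circuit for $f$. Affine substitutions do not increase $\cc$. The border complexity $\bcc(f)$ is the least $r$ such that $f$ is a coefficientwise limit of polynomials $g$ with $\cc(g)\leq r$. Splitting each gate into its homogeneous parts of degrees $0,\dots,d$ shows that the degree $d$ part of $g$ has complexity at most $(d+1)^2\cc(g)$.

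\paragraph{Taylor forms}
Let $f\in\C[x_1,\dots,x_m]$. For a point $z\in\C^m$ and a matrix $L\in\C^{m\times k}$, put
\[
J_f(z,L):=\text{the homogeneous part of degree $d$ of } f(z+Ly)\ \in\ \C[y_1,\dots,y_k]_d .
\]
We call these the \emph{Taylor forms} of $f$. The numbers $d$ and $k$ will always be those in the format of the metapolynomial under discussion. In the applications they are much smaller than $m$ and $\deg f$.

For example, the discriminant $c_{11}^2-4c_{20}c_{02}$ vanishes on all Taylor forms of $f$ exactly when the Hessian of $f$ has rank at most one everywhere. This holds for a univariate polynomial in a linear form, and it is a severe restriction on $f$. Our main theorem says that every metapolynomial with a small circuit imposes a severe restriction: it forces $f$ to have a small circuit.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\Delta\neq0$ be a metapolynomial of format $(\delta,d,k)$ with a circuit of size $s$. Let $m\geq1$ and $D\geq d$, and put
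\[
B:=\binom{D+k}{k},\qquad M:=\binom{m+d}{d}.
\]
Suppose that $f\in\C[x_1,\dots,x_m]$ has degree at most $D$ and that $\Delta$ vanishes on all Taylor forms of $f$. Then the following hold, with absolute implied constants.
\begin{enumerate}
\item $\cc(f)\leq(\delta sBM)^{O(1)}$.
\item Given $m$, $D$, the circuit for $\Delta$ and its format, a randomized algorithm finds such a circuit for $f$ with probability at least $2/3$. It evaluates $f$ at no more than $BM$ integer points, chosen in advance, and performs $(\delta sBM)^{O(1)}$ arithmetic operations and zero tests.
\end{enumerate}
\end{theorem}

Note that $BM\leq(D+1)^k(m+1)^d$, whereas $f$ can have $\binom{m+D}{D}$ monomials. Read contrapositively, the theorem says that the Taylor forms of a hard polynomial are a hitting set. This hitting set is useful because the Taylor forms of an easy polynomial are easy.

\begin{corollary}\label{cor:main}
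Let $\Delta,m,D$ be as in Theorem~\ref{thm:main}, and suppose that $\Delta$ vanishes on all forms in $\C[y_1,\dots,y_k]_d$ of complexity at most $(d+1)^2r$. Let $f\in\C[x_1,\dots,x_m]$ satisfy $\deg f\leq D$ and $\bcc(f)\leq r$. Then $\Delta$ vanishes on all Taylor forms of $f$, so both conclusions of Theorem~\ref{thm:main} hold for $f$.
\end{corollary}
\begin{proof}
Fix $z$ and $L$. If $\cc(g)\leq r$, then $\cc(J_g(z,L))\leq(d+1)^2r$, and so $\Delta(J_g(z,L))=0$. The form $J_g(z,L)$ depends linearly on $g$, and all these $g$ have degree at most $2^r$. The equation therefore passes to the limit $f$.
\end{proof}

\begin{remark}
Neither binomial coefficient can be dropped from Theorem~\ref{thm:main}. A circuit of size $r$ has at most $r(m+1)$ constants. So a linear space of polynomials of dimension $R$ has an element of complexity at least $R/(m+1)$. All Taylor forms of a polynomial of degree less than $d$ are zero, and these polynomials form a space of dimension $Md/(m+d)$.

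Next let $d\geq2$, and let $\Delta$ be a nonzero $k\times k$ minor of the coefficient matrix of the first partial derivatives. It vanishes on the Taylor forms of every polynomial in $k-1$ variables. Those of degree at most $D$ form a space of dimension $Bk/(D+k)$.
\end{remark}

\paragraph{Organization of the paper}
Section~\ref{sec:context} derives the consequences for natural proofs, learning and border complexity, and compares them with earlier work. Section~\ref{sec:outline} explains the proof of Theorem~\ref{thm:main}. Section~\ref{sec:pde} turns $\Delta$ into a nondegenerate differential equation, and Section~\ref{sec:cauchy} solves that equation by a circuit. Appendix~\ref{sec:converse} constructs natural proofs from learners.

\section{Context and consequences of the main theorem}\label{sec:context}

\subsection{Algebraic natural proofs}

A p-family is a sequence of polynomials with polynomially bounded degree and number of variables. It lies in $\VP$, $\overline{\VP}$, $\VQP$ or $\overline{\VQP}$ if $\cc$ or $\bcc$ is polynomially or quasipolynomially bounded, the bar referring to $\bcc$. Let $X_{n,r}$ be the set of forms of degree $n$ and complexity at most $r$.

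Consider a sequence $(\Delta_n)$ of metapolynomials of formats $(\delta(n),n,k(n))$. Assume that $k(n)$ is polynomially bounded in $n$, and that $\delta(n)$ is polynomially bounded in the number $N(n)=\binom{k(n)+n-1}{n}$ of metavariables. The sequence lies in $\metaVP$, respectively $\metaVQP$, if $\cc(\Delta_n)$ is polynomially, respectively quasipolynomially, bounded in $N(n)$.

\begin{definition}[\cite{BDGIL24}, after \cite{FSV18,GKSS17}]\label{def:natural}
An \emph{algebraic natural proof} for $\VP$ is a sequence $(\Delta_n)\in\metaVQP$ with infinitely many nonzero terms such that, for every $j$, the metapolynomial $\Delta_n$ vanishes on $X_{n,n^j}$ for all large $n$.
\end{definition}

We call a natural proof \emph{almost everywhere} if $\Delta_n\neq0$ for all large $n$. The definition requires vanishing on all easy forms. Equations that vanish only on easy forms with small integer coefficients are known to exist \cite{CKRST20}, and our results do not apply to them.

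We use $\Delta_n$ on polynomials whose degree and number of variables are a large power of $n$. The next lemma records the parameters.

\begin{lemma}\label{lem:scale}
Let $(\Delta_n)$ be an algebraic natural proof for $\VP$ and let $\varepsilon>0$. There is an integer $b\geq1$ such that the following hold for every fixed integer $a\geq1$, with $n=\lfloor t^{1/b}\rfloor$.
\begin{enumerate}
\item For large $t$, $\Delta_n$ vanishes on the Taylor forms of every $f$ with $\bcc(f)\leq t^a$.
\item For $\Delta=\Delta_n\neq0$, $s=\cc(\Delta_n)$ and $m=D=t^a$, we have $\delta sBM=2^{o(t^\varepsilon)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $N(n)\leq2^{k(n)+n}$, there is $c\geq1$ such that $k(n)\leq n^c$ and $\delta(n),\cc(\Delta_n)\leq2^{n^c}$ for large $n$. Take $b>c/\varepsilon$. We have $(n+1)^2t^a\leq(n+1)^{ab+2}$, which is polynomially bounded in $n$. So the first claim follows as in Corollary~\ref{cor:main}. For the second, $\log(\delta sBM)=O(n^c\log t)=O(t^{c/b}\log t)$.
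\end{proof}

\subsection{Learning algebraic circuits}

Learning, also called reconstruction, is the task of finding a circuit for a polynomial from its values. Kayal and Saha \cite{KS19} and Garg, Kayal and Saha \cite{GKS20} derive learning algorithms from specific rank-based lower bounds. These algorithms work for restricted circuits under nondegeneracy conditions, and they recover the original circuit. We allow an arbitrary natural proof and an arbitrary circuit, and we return a larger circuit for the same polynomial. This is the guarantee of \cite{CIKK16}, except that our output is exactly correct.

We use the following nonuniform model.

\begin{definition}\label{def:learner}
A \emph{learner of cost $T$} is a randomized algebraic computation tree of depth at most $T$ with access to a polynomial $f$. In one step it can
\begin{itemize}
\item toss a coin, or test an earlier result for zero, and branch on the outcome;
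\item introduce a complex constant, or add or multiply two earlier results;
\item ask for the value of $f$ at a point whose coordinates are earlier results.
\end{itemize}
At a leaf it outputs two circuits of size at most $T$, whose constants are earlier results. They compute polynomials $P$ and $Q$. We require that, along each path, the coefficients of $P$ and $Q$ have degree at most $T$ as polynomials in the coefficients of $f$. The learner \emph{learns} a set of polynomials if, for every $f$ in the set, $Q\neq0$ and $P=Qf$ with probability at least $2/3$.
\end{definition}

The degree requirement corresponds to the bound on $\delta(n)$ in Definition~\ref{def:natural}. The quotient $P/Q$ can be turned into an ordinary circuit by Lemma~\ref{lem:strassen} below.

Let $\calE_t$ be the set of $f\in\C[x_1,\dots,x_t]$ with $\deg f\leq t$ and $\cc(f)\leq t$. Define $\calB_t\supseteq\calE_t$ in the same way with $\bcc$ in place of $\cc$.

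\begin{theorem}[Natural proofs are equivalent to learning]\label{thm:equiv}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\VP$ has an algebraic natural proof.
\item[(b)] For every $\varepsilon>0$ and infinitely many $t$, the set $\calB_t$ has a learner of cost $2^{t^\varepsilon}$.
\item[(c)] For every $\varepsilon>0$ and infinitely many $t$, the set $\calE_t$ has a learner of cost $2^{t^\varepsilon}$.
\item[(d)] $\VP$ has an algebraic natural proof in $\metaVP$ with $k(n)=n$.
\end{enumerate}
The same holds with almost everywhere natural proofs in (a) and (d), and all large $t$ in (b) and (c).
\end{theorem}
\begin{proof}
The implications (b)$\Rightarrow$(c) and (d)$\Rightarrow$(a) are trivial, and (c)$\Rightarrow$(d) is proved in Appendix~\ref{sec:converse}.

Assume (a), fix $\varepsilon$, and apply Lemma~\ref{lem:scale} with $a=1$. Let $t$ be large and such that $\Delta_n\neq0$ for $n=\lfloor t^{1/b}\rfloor$. There are infinitely many such $t$, and all large $t$ qualify if the natural proof is almost everywhere. The metapolynomial $\Delta_n$ vanishes on the Taylor forms of every $f\in\calB_t$. By Corollary~\ref{cor:learner}, the algorithm of Theorem~\ref{thm:main} gives a learner for $\calB_t$ of cost $(\delta sBM)^{O(1)}\leq2^{t^\varepsilon}$.
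\end{proof}

Thus the barrier holds as soon as algebraic circuits are exponentially hard to learn in the worst case. Nothing has to be assumed about pseudorandomness of coefficient vectors, or about any distribution on circuits. For Boolean circuits, an equivalence of this kind is due to Oliveira and Santhanam \cite{OS17}.

\subsection{Border complexity}

Metapolynomials cannot distinguish a class from its closure, so the distance between $\VP$ and $\overline{\VP}$ is a basic problem of geometric complexity theory \cite{BLMW11,GMQ16}. The general conversion of approximate circuits into exact ones has exponential cost \cite{Bur04}. Efficient conversions are known for restricted models, such as depth three circuits of bounded top fan-in \cite{DDS21}. The next theorem ties this problem to the barrier.

\begin{theorem}\label{thm:border}
\begin{enumerate}
\item If $\VP$ has an almost everywhere natural proof, then every $(f_t)\in\overline{\VP}$ satisfies $\cc(f_t)\leq2^{t^{o(1)}}$.
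\item If some $(f_t)\in\overline{\VP}$ satisfies $\cc(f_t)\geq2^{t^\varepsilon}$ for some $\varepsilon>0$ and all large $t$, then $\VP$ has no algebraic natural proof.
\item Suppose that $(\Delta_n)$ is an almost everywhere natural proof and that, for some $\eta>0$ and all large $n$, $\Delta_n$ vanishes on $X_{n,r}$ with $r=2^{n^\eta}$. Then $\overline{\VQP}=\VQP$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $(\Delta_n)$ be a natural proof, let $(f_t)\in\overline{\VP}$, and let $\varepsilon>0$. Choose $a$ such that $t^a$ bounds the degree, the number of variables and the border complexity of $f_t$ for large $t$. By Lemma~\ref{lem:scale} and Theorem~\ref{thm:main}, we have $\cc(f_t)\leq2^{o(t^\varepsilon)}$ along the set of $t$ with $\Delta_{\lfloor t^{1/b}\rfloor}\neq0$. This set is infinite, which proves the second claim. It is cofinite for an almost everywhere natural proof, which proves the first.

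For the third claim, let $(f_t)$ be a p-family with $\bcc(f_t)\leq2^{(\log t)^a}$ for large $t$, where $a\geq1$. Put $n=\lceil(\log t)^{2a/\eta}\rceil$. Then $(n+1)^2\,\bcc(f_t)\leq2^{n^\eta}$ for large $t$. Corollary~\ref{cor:main} with $D=\max\{n,\deg f_t\}$ gives $\log\cc(f_t)\leq n^{O(1)}\log t\leq(\log t)^{O(1)}$.
\end{proof}

The hypothesis of the second claim is an ordinary circuit lower bound for one family, and the family need not be explicit. Under the hypothesis of the third claim, Valiant's extended conjecture $\VNP\not\subseteq\VQP$ is equivalent to its border version.

\subsection{Lower bounds from a single natural proof}

Definition~\ref{def:natural} asks only that $\Delta_n$ be nonzero. A natural proof might therefore certify the hardness of generic polynomials and still vanish on every polynomial of interest. This defect can always be repaired.

\begin{corollary}\label{cor:complete}
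Suppose that $\VP$ has an almost everywhere natural proof. Let $(f_t)$ be a p-family of forms with $\deg f_t=t$ and $\cc(f_t)\geq2^{t^\varepsilon}$ for some $\varepsilon>0$ and all large $t$. Then $\VP$ has a natural proof $(\Delta'_t)\in\metaVP$ with $\Delta'_t(f_t)\neq0$ for all large $t$.
\end{corollary}
\begin{proof}
Take $b$ and $n$ from Lemma~\ref{lem:scale}. For large $t$, Theorem~\ref{thm:main} provides $z$ and $L$ with $\Delta_n(J_{f_t}(z,L))\neq0$. On forms $g$ of degree $t$ in the variables of $f_t$, define
\[
\Delta'_t(g):=\Delta_n(J_g(z,L)).
\]
By the lemma, $\Delta'_t$ vanishes on $X_{t,t^a}$ for every $a$ and all large $t$. It arises from $\Delta_n$ by a linear substitution, so its degree and complexity are $2^{o(t^\varepsilon)}$. Writing $f_t$ as a sum of monomials shows that the number of metavariables is at least $\cc(f_t)/(2t)$. Hence $(\Delta'_t)\in\metaVP$.
\end{proof}

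With random $z$ and $L$, the same test distinguishes polynomial from exponential complexity on every input. This is an algebraic analogue of Hirahara's worst-case to average-case reduction for the minimum circuit size problem \cite{Hir18}.

\begin{remark}
The Taylor forms of the permanent lie in $\VNP$, because that class is closed under affine substitutions and homogeneous parts. Applying Theorem~\ref{thm:main} to the permanent therefore recovers the barrier for $\VNP$ of \cite{KRST22}.
\end{remark}

\section{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

The Boolean argument of \cite{CIKK16} feeds the unknown function to the Nisan--Wigderson generator. If the function is easy, then each output of the generator is the truth table of an easy function. The algebraic version of this generator \cite{KI04} outputs a list of values of $f$, but a metapolynomial expects a list of coefficients. Packing the values into coefficients takes an exponential sum. This is why the argument of \cite{KRST22} reaches $\VNP$ and not $\VP$. Taylor forms avoid the sum, since their coefficients are derivatives of $f$.

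The price is that a metapolynomial now gives a differential equation. If $\Delta$ vanishes on the Taylor forms of $f$, then the restriction of $f$ to any $k$-dimensional affine subspace satisfies one fixed partial differential equation of order $d$. After replacing $\Delta$ by a suitable derivative, we can solve this equation for the $d$-th derivative in the last coordinate. As in the Cauchy--Kovalevskaya theorem, a solution is then determined by its derivatives of order at most $d$ across the hyperplane $y_k=0$.

Fix a random affine subspace of dimension $k-1$ in $\C^m$, and let it play the role of this hyperplane. To evaluate $f$ at a new point, add the direction $x$ leading to that point as the $k$-th coordinate, and solve the equation there. The solution has only $B$ coefficients. The initial data are polynomials of degree at most $d$ in $x$, so they have only $M$ monomials each and can be found by interpolation. Running the solver on these polynomials gives a circuit for $f$.

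The closest earlier argument is that of Guo, Kumar, Saptharishi and Solomon \cite{GKSS22}. They use a Taylor expansion of a hard polynomial as a generator, and they rebuild the polynomial degree by degree from an annihilator. Kopparty \cite{Kop15} solves ordinary differential equations in a similar way to decode multiplicity codes. The generator of \cite{GKSS22} outputs one value for each homogeneous part of the expansion. Ours outputs all coefficients of one homogeneous part on a subspace, so that its output is the coefficient vector of a polynomial essentially as easy as $f$. It matters that the equation holds on all subspaces. A single equation in $m$ variables leaves initial data in $m-1$ variables, which can be as hard as $f$.

\section{Metapolynomials as differential equations}\label{sec:pde}

\subsection{The equation of a metapolynomial}

Let $\Gamma$ be a metapolynomial on $\C[y_1,\dots,y_k]_d$, and let $F\in\C[y_1,\dots,y_k]$ have any degree. Let $\Gamma[F]\in\C[y_1,\dots,y_k]$ be the result of substituting
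\[
c_\mu\longmapsto\frac{1}{\mu!}\,\partial^\mu F\qquad(|\mu|=d)
\]
in $\Gamma$. We call $F$ a \emph{solution} of $\Gamma$ if $\Gamma[F]=0$.

\begin{lemma}\label{lem:solution}
If $\Gamma$ vanishes on all Taylor forms of $f$, then $F(y)=f(z+Ly)$ is a solution of $\Gamma$ for all $z$ and $L$.
\end{lemma}
\begin{proof}
For $v\in\C^k$, the number $\partial^\mu F(v)/\mu!$ is the coefficient of $y^\mu$ in $F(v+y)=f(z+Lv+Ly)$. Hence $\Gamma[F](v)=\Gamma(J_f(z+Lv,L))=0$.
\end{proof}

Put $\tau:=(0,\dots,0,d)\in\N^k$. As in differential algebra, we call $K:=\partial\Gamma/\partial c_\tau$ the \emph{separant} of $\Gamma$. It is the only quantity by which we will divide.

\begin{example}
The discriminant $\Gamma=c_{11}^2-4c_{20}c_{02}$ has separant $K=-4c_{20}$. For $F=\sum c_{ij}y_1^iy_2^j$, the coefficient of $y_2$ in $\Gamma[F]$ is $4c_{11}c_{12}-4c_{21}c_{02}-12c_{20}c_{03}$. So a solution with $c_{20}\neq0$ satisfies
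\[
c_{03}=\frac{c_{11}c_{12}-c_{21}c_{02}}{3c_{20}}.
\]
This expresses the coefficient of $y_2^3$ through coefficients of monomials of degree at most $2$ in $y_2$.
\end{example}

\subsection{Making the separant nonzero}

The separant of $\Delta$ may vanish on all Taylor forms of $f$, for instance when $\Delta$ is a square. We remove this degeneracy by differentiating and changing coordinates.

For $\lambda\in\C^{k-1}$, put $\ell_\lambda:=y_k+\sum_{i<k}\lambda_iy_i$. Let $g_\lambda$ be the invertible linear map on forms that substitutes $\ell_\lambda$ for $y_k$. For $u\in\C[y_1,\dots,y_k]_d$ and $0\leq j<\delta$, define metapolynomials in the form $p$ by
\begin{align*}
\Gamma_j(p)&:=\text{the coefficient of $\alpha^j$ in }\Delta\bigl(g_\lambda(p+\alpha u)\bigr),\\
K_j(p)&:=\text{the coefficient of $\alpha^j\beta$ in }\Delta\bigl(g_\lambda(p+\alpha u+\beta y_k^d)\bigr).
\end{align*}
Then $\Gamma_j$ has format $(\delta-j,d,k)$ and separant $K_j$. Interpolation in $\alpha$ gives a circuit of size $O(\delta s)$ for $\Gamma_j$. Differentiating it gate by gate gives one of size $O(\delta s)$ for $K_j$.

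\begin{lemma}\label{lem:separant}
Under the hypotheses of Theorem~\ref{thm:main}, there is an integer $\rho$ with $0\leq\rho<\delta$, depending only on $\Delta$ and $f$, with the following properties.
\begin{enumerate}
\item For all $\lambda$ and $u$, the metapolynomials $K_0,\dots,K_{\rho-1}$ and $\Gamma_\rho$ vanish on all Taylor forms of $f$.
\item $K_\rho(J_f(z,L))$ is a nonzero polynomial in $(\lambda,u,z,L)$ of degree at most $2\delta D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\calT$ be the set of Taylor forms of $f$. We have $J_f(z,L)(Ay)=J_f(z,LA)(y)$ for every $k\times k$ matrix $A$. Hence $g_\lambda\calT=\calT$.

Write $\mathrm{d}^i\Delta(p)$ for the symmetric $i$-linear form of $i$-th derivatives of $\Delta$ at $p$. Let $\rho+1$ be the least $i$ such that $\mathrm{d}^i\Delta(p)\neq0$ for some $p\in\calT$. Since $\Delta$ vanishes on $\calT$ and $\mathrm{d}^\delta\Delta$ is a nonzero constant, we have $1\leq\rho+1\leq\delta$. Taylor's formula gives
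\begin{align*}
j!\,\Gamma_j(p)&=\mathrm{d}^j\Delta(g_\lambda p)[g_\lambda u,\dots,g_\lambda u],\\
j!\,K_j(p)&=\mathrm{d}^{j+1}\Delta(g_\lambda p)[g_\lambda u,\dots,g_\lambda u,\ell_\lambda^d].
\end{align*}
The first claim follows from the minimality of $\rho$.

Choose $p_0\in\calT$ with $\mathrm{d}^{\rho+1}\Delta(p_0)\neq0$. A nonzero symmetric multilinear form is nonzero somewhere on the diagonal. So there is $u_0$ such that the linear functional $\mathrm{d}^{\rho+1}\Delta(p_0)[u_0,\dots,u_0,\,\cdot\,]$ is nonzero. The powers $\ell_\lambda^d$ span $\C[y_1,\dots,y_k]_d$, as one sees by expanding in $\lambda$. Hence the functional is nonzero on some $\ell_\lambda^d$. For this $\lambda$, take $u=g_\lambda^{-1}u_0$ and $p=g_\lambda^{-1}p_0\in\calT$. Then $K_\rho(p)\neq0$.

Finally, each coefficient of $g_\lambda(J_f(z,L)+\alpha u+\beta y_k^d)$ has degree at most $d$ in $\lambda$ and at most $D$ in $(u,z,L)$. This gives the degree bound $\delta(d+D)\leq2\delta D$.
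\end{proof}

\section{Efficient solution of the Cauchy problem}\label{sec:cauchy}

We first express the solutions of a metapolynomial through their initial data. We then implement this expression by a circuit and prove Theorem~\ref{thm:main}.

\subsection{The recursion}

Fix $D\geq d$ and a metapolynomial $\Gamma$ of format $(\delta',d,k)$, with $\delta'\leq\delta$, whose separant $K$ is not the zero polynomial. We now use variables $c_\gamma$ for all $B$ exponents $\gamma\in\N^k$ with $|\gamma|\leq D$. A function of these variables is evaluated at a polynomial $F$ by substituting the coefficients of $F$.

Call $\gamma$, and the variable $c_\gamma$, \emph{initial} if $\gamma_k\leq d$, and \emph{unknown} otherwise. All variables of $K$ are initial. Put $\omega(\nu):=|\nu|+\nu_k$, and define the \emph{height} of an unknown $\gamma$ as
\[
h(\gamma):=\omega(\gamma-\tau)=\omega(\gamma)-2d .
\]
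Then $1\leq h(\gamma)\leq2(D-d)$. Let $G:=\sum_{|\gamma|\leq D}c_\gamma y^\gamma$ be the generic polynomial.

\begin{lemma}\label{lem:triangular}
Let $\gamma$ be unknown. The coefficient of $y^{\gamma-\tau}$ in $\Gamma[G]$ has the form
\[
\binom{\gamma_k}{d}K\,c_\gamma+\Theta_\gamma ,
\]
where $\deg\Theta_\gamma\leq\delta$. If $c_{\gamma^1},\dots,c_{\gamma^q}$ are the unknown factors of a monomial of $\Theta_\gamma$, listed with multiplicity, then
\begin{equation}\label{eq:heights}
h(\gamma^i)<h(\gamma)\ \text{ for all $i$},\qquad h(\gamma^1)+\dots+h(\gamma^q)\leq h(\gamma).
\end{equation}
\end{lemma}
\begin{proof}
We have $\partial^\mu G/\mu!=\sum_\sigma\binom{\sigma+\mu}{\mu}c_{\sigma+\mu}y^\sigma$. Put $\nu=\gamma-\tau$. A monomial $\prod_ic_{\mu^i}$ of $\Gamma$ contributes to the coefficient of $y^\nu$ the terms
\[
\prod_i\binom{\nu^i+\mu^i}{\mu^i}c_{\nu^i+\mu^i},\qquad\text{where }\sum_i\nu^i=\nu .
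\]
Since $|\mu^i|=d$, we have $\omega(\mu^i)\leq2d$, with equality only for $\mu^i=\tau$. So an unknown factor satisfies
\[
h(\nu^i+\mu^i)\leq\omega(\nu^i)\leq\omega(\nu)=h(\gamma).
\]
As $\omega$ is additive, the heights of the unknown factors sum to at most $h(\gamma)$.

A factor has height $h(\gamma)$ only if $\mu^i=\tau$ and $\nu^i=\nu$. Then all other $\nu^j$ are zero, and the term equals $\binom{\gamma_k}{d}c_\gamma\prod_{j\neq i}c_{\mu^j}$. By the product rule, these terms add up to $\binom{\gamma_k}{d}Kc_\gamma$. The remaining terms form $\Theta_\gamma$.
\end{proof}

Define rational functions $R_\gamma$ of the initial variables. For initial $\gamma$, put $R_\gamma:=c_\gamma$. For unknown $\gamma$, in order of increasing height, put
\begin{equation}\label{eq:recursion}
R_\gamma:=-\frac{\Theta_\gamma(R)}{\binom{\gamma_k}{d}K}.
\end{equation}
Here $\Theta_\gamma(R)$ is obtained by replacing each $c_{\gamma'}$ by $R_{\gamma'}$, which is well defined by \eqref{eq:heights}. Although the recursion composes polynomials many times, the degrees stay small.

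\begin{lemma}\label{lem:degree}
For unknown $\gamma$ of height $h$, the function $K^{2h-1}R_\gamma$ is a polynomial of degree at most $\delta(2h-1)$.
\end{lemma}
\begin{proof}
We use induction on $h$. Take a monomial of $\Theta_\gamma$ with unknown factors $c_{\gamma^1},\dots,c_{\gamma^q}$. Then
\[
\sum_{i=1}^q\bigl(2h(\gamma^i)-1\bigr)\leq2h-2 .
\]
This is clear for $q=0$. It follows from the first part of \eqref{eq:heights} for $q=1$, and from the second part for $q\geq2$. Since $\deg K\leq\delta$, the induction hypothesis shows that $K^{2h-2}\Theta_\gamma(R)$ is a polynomial of degree at most $\delta+\delta(2h-2)$. Now apply \eqref{eq:recursion}.
\end{proof}

\subsection{Circuit constructions}

We use Strassen's elimination of divisions in the following form.

\begin{lemma}[{\cite{Str73}, see \cite[Section 7.1]{BCS97}}]\label{lem:strassen}
Let a polynomial of degree at most $e$, where $e\geq1$, be computed by a circuit of size $r$ with divisions. Given a point at which all divisors in the circuit are nonzero, one can construct a circuit of size $O(e^2r)$ without divisions for the same polynomial. The number of operations needed is polynomial in $e$, $r$ and the number of variables.
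\end{lemma}

\begin{theorem}\label{thm:cauchy}
Let $\Gamma$ be as above, with a circuit of size $s'$. There is a polynomial $\Phi$ in the initial variables, of degree at most $4\delta D+1$, such that every solution $F$ of $\Gamma$ of degree at most $D$ satisfies
\begin{equation}\label{eq:extrapolate}
K(F)^{4D}\cdot F(0,\dots,0,1)=\Phi(F).
\end{equation}
Moreover, $\cc(\Phi)\leq(\delta s'B)^{O(1)}$. Given a point where $K\neq0$, such a circuit can be constructed with $(\delta s'B)^{O(1)}$ operations.
\end{theorem}
\begin{proof}
Put
\[
\Phi:=K^{4D}\sum_{j=0}^DR_{(0,\dots,0,j)} .
\]
Every height $h$ satisfies $2h-1<4D$. By Lemma~\ref{lem:degree}, $\Phi$ is a polynomial of degree at most $4\delta D+1$, and it is divisible by $K$.

Let $F$ be a solution. If $K(F)=0$, then both sides of \eqref{eq:extrapolate} vanish. Otherwise Lemma~\ref{lem:triangular} and induction on the height show that $R_\gamma(F)$ is the coefficient of $y^\gamma$ in $F$, for every $\gamma$. This gives \eqref{eq:extrapolate}.

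We compute the $R_\gamma$ one at a time, in order of increasing height. To find $\Theta_\gamma(R)$, let $G'$ be obtained from $G$ by substituting $R_{\gamma'}$ for each $c_{\gamma'}$ that is initial or already treated, and $0$ for all others. By Lemma~\ref{lem:triangular}, $\Theta_\gamma(R)$ is the coefficient of $y^{\gamma-\tau}$ in $\Gamma[G']$.

We obtain this coefficient by running the circuit for $\Gamma$ on the polynomials $\partial^\mu G'/\mu!$. At each gate we store the $B$ coefficients of the monomials of degree at most $D$ in $y$. Each gate costs $O(B^2)$ operations. This includes the affine input gates, since $\Gamma$ has at most $B$ variables. The separant has a circuit of size $O(s')$. So all $R_\gamma$, and hence $\Phi$, are computed by a circuit of size $O(s'B^3)$ whose only divisor is $K$. As $D<B$, Lemma~\ref{lem:strassen} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
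It suffices to prove the second claim. The algorithm has four steps.

\emph{Step 1: random choices.} Let $H$ be the least power of two with $H\geq6\delta D$. Choose all coordinates of $\lambda$, $u$, $z$ and $L$ independently and uniformly from $\{1,\dots,H\}$. Let $\rho$ be as in Lemma~\ref{lem:separant}. By the Schwartz--Zippel lemma, with probability at least $2/3$,
\begin{equation}\label{eq:good}
K_\rho(J_f(z,L))\neq0 .
\end{equation}
We show that the algorithm succeeds whenever \eqref{eq:good} holds.

\emph{Step 2: the initial data.} Let $w\in\C^m$ be the last column of $L$. For $x\in\C^m$, let $L_x$ be $L$ with its last column replaced by $x$. Write
\[
F_x(y):=f(z+L_xy)=\sum_{|\gamma|\leq D}\varphi_\gamma(x)\,y^\gamma .
\]
The vector $x$ enters only through the product $y_kx$. Hence $\varphi_\gamma$ is a form of degree $\gamma_k$ in $x$. In particular, it has degree at most $d$ when $\gamma$ is initial.

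Query $f(z+L_xy)$ for the $BM$ pairs $(x,y)\in\N^m\times\N^k$ with $|x|\leq d$ and $|y|\leq D$. A polynomial of degree at most $e$ is determined by its values at the nonnegative integer points of coordinate sum at most $e$. So interpolation in $y$, and then in $x$, gives all coefficients of all $\varphi_\gamma$ with $\gamma$ initial. These polynomials are computed together by $O(BM)$ gates.

\emph{Step 3: the equation.} Since $L_w=L$, we know the form $J_f(z,L)=\sum_{|\mu|=d}\varphi_\mu(w)y^\mu$. Find the least $j$ with $K_j(J_f(z,L))\neq0$. By Lemma~\ref{lem:separant} and \eqref{eq:good}, it equals $\rho$. Construct the circuit for the polynomial $\Phi$ of Theorem~\ref{thm:cauchy} for $\Gamma=\Gamma_\rho$. Here $s'=O(\delta s)$, and $K_\rho$ is nonzero at the known point $(\varphi_\gamma(w))_{\gamma\text{ initial}}$.

\emph{Step 4: the circuit.} By Lemmas~\ref{lem:separant} and~\ref{lem:solution}, $F_x$ is a solution of $\Gamma_\rho$ for every $x\in\C^m$. Also $F_x(0,\dots,0,1)=f(z+x)$. So \eqref{eq:extrapolate} gives the polynomial identity
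\begin{equation}\label{eq:quotient}
K_\rho(\varphi(x))^{4D}\cdot f(z+x)=\Phi(\varphi(x)),
\end{equation}
where $\varphi=(\varphi_\gamma)_{\gamma\text{ initial}}$. Thus $f(z+x)$ is a quotient of two polynomials for which we have circuits of size $(\delta sBM)^{O(1)}$. By \eqref{eq:good}, the denominator is nonzero at $x=w$. Remove the division by Lemma~\ref{lem:strassen}, and substitute $x-z$ for $x$.

Since $D,k<B$ and $m,d<M$, every step takes $(\delta sBM)^{O(1)}$ operations.
\end{proof}

\begin{corollary}\label{cor:learner}
For fixed $\Delta,m,D$, the set of all $f$ satisfying the hypotheses of Theorem~\ref{thm:main} has a learner of cost $(\delta sBM)^{O(1)}$ in the sense of Definition~\ref{def:learner}.
\end{corollary}
\begin{proof}
For each choice of $\lambda,u$ and each $j$ with $K_j\neq0$, fix in advance a circuit without divisions for the polynomial $\Phi$ belonging to $\Gamma_j$. It does not depend on $f$. Steps 1 and 2, and the search for $j$ in Step 3, need no division by data. The learner outputs circuits for
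\[
P(x)=\Phi(\varphi(x-z)),\qquad Q(x)=K_j(\varphi(x-z))^{4D},
\]
or for $P=Q=0$ if no $j$ is found. By \eqref{eq:quotient}, the output is correct whenever \eqref{eq:good} holds. The $\varphi_\gamma$ depend linearly on $f$, so $P$ and $Q$ have degree at most $4\delta D+1$ in the coefficients of $f$.
\end{proof}

\appendix

\section{Natural proofs from learners}\label{sec:converse}

We prove the implication (c)$\Rightarrow$(d) of Theorem~\ref{thm:equiv}. Put $V_n:=\C[x_1,\dots,x_n]_n$ and $N:=\dim V_n\geq2^{n-1}$. Call $n$ \emph{$j$-good} if some nonzero metapolynomial of format $(\delta,n,n)$, with degree and complexity at most $N^2$, vanishes on $X_{n,n^j}\cap V_n$.

\begin{lemma}\label{lem:converse}
Fix $j\geq1$ and put $\varepsilon=1/(4j+6)$. If $t$ is large enough and $\calE_t$ has a learner of cost $T\leq2^{t^\varepsilon}$, then $n=\lceil t^{2\varepsilon}\rceil$ is $j$-good.
\end{lemma}
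\begin{proof}
We have $T\leq2^{\sqrt n}<N$ and $(n-1)^{2j+3}\leq t\leq n^{2j+3}$.

We first enclose the easy forms in an irreducible set. Start with the list $1,x_1,\dots,x_n$. Append to it, $n^j$ times, a product of two linear combinations of its entries. Finally take the degree $n$ part of a linear combination of all entries. Let $U\subseteq V_n$ be the set of forms obtained in this way. It is the image of an affine space under a polynomial map, so its Zariski closure is irreducible. It contains $X_{n,n^j}\cap V_n$. Its elements have complexity $O(n^{2j+2})$, so $U\subseteq\calE_t$ for large $t$.

Each $f\in U$ reaches, for some coin tosses, a leaf with correct output. There are finitely many leaves. So there is one leaf at which this happens for all $f$ in a Zariski dense subset $U'$ of $U$. Follow the path to this leaf and ignore its tests. This assigns to \emph{every} $f\in V_n$ polynomials $P_f$ and $Q_f$ that depend polynomially on $f$. The identity $P_f=Q_ff$ holds on $U'$, and hence on $U$.

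Fix $f_0\in U'$. On input $f_0$ the path queries at most $T<N$ points, so some nonzero $g\in V_n$ vanishes at all of them. On input $f_0+g$ the path then makes the same queries and receives the same answers. Thus $P_{f_0+g}=P_{f_0}$ and $Q_{f_0+g}=Q_{f_0}$. Choose $v\in\C^t$ with $Q_{f_0}(v)g(v)\neq0$, and put
\[
\Psi(f):=Q_f(v)f(v)-P_f(v).
\]
Then $\Psi$ vanishes on $U$, while $\Psi(f_0+g)=Q_{f_0}(v)g(v)\neq0$.

The degree of $\Psi$ is at most $T+1$. A query can be answered from the coefficients of $f$ with $O(nN)$ gates, and the output circuits can be evaluated at $v$ with $O(Tt)$ gates. So $\cc(\Psi)=O(T(nN+t))$. Since $U$ is closed under scaling, every homogeneous component of $\Psi$ vanishes on $U$. By interpolation, a nonzero component has complexity $O(T^2(nN+t))$, which is at most $N^2$ for large $t$.
\end{proof}

\begin{proof}[Proof of (c)$\Rightarrow$(d) in Theorem~\ref{thm:equiv}]
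By Lemma~\ref{lem:converse}, for every $j$ there are infinitely many $j$-good integers. Choose $n_1<n_2<\cdots$ such that $n_j$ is $j$-good. Let $\Delta_{n_j}$ be a witness, and put $\Delta_n=0$ for all other $n$. This is a natural proof in $\metaVP$ with $k(n)=n$.

Now suppose that (c) holds for all large $t$. The map $t\mapsto\lceil t^{2\varepsilon}\rceil$ takes every positive integer value, so for each $j$ all large $n$ are $j$-good. Choose $n_1<n_2<\cdots$ such that every $n\geq n_j$ is $j$-good. For $n_j\leq n<n_{j+1}$, let $\Delta_n$ witness that $n$ is $j$-good, and put $\Delta_n=0$ for $n<n_1$. This natural proof is almost everywhere.
\end{proof}

\end{document}
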